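\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mono}{mono}
\DeclareMathOperator{\Aut}{Aut}

\title{The threshold constant in the random Ramsey theorem for norming graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The R\"odl--Ruci\'nski theorem and the now resolved Kohayakawa--Kreuter conjecture locate the threshold for Ramsey properties of $G_{n,p}$ up to a constant factor. We identify this constant, for any number $r$ of colours, for every strictly $2$-balanced weakly norming graph $H$ containing a cycle. This class includes even cycles, complete bipartite graphs and hypercubes. If $H$ has $k$ edges, then $G_{n,p}\to(H)_r$ has a sharp threshold at
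\[
\big(\tfrac12|\Aut(H)|\,\alpha_{k,r}\big)^{1/(k-1)}\,n^{-1/m_2(H)},
\]
where $\alpha_{k,r}$ is the $r$-colourability threshold of the random $k$-uniform hypergraph. For these graphs this answers a question of Friedgut, Kuperwasser, Samotij and Schacht. We also identify the least number of monochromatic copies of $H$ throughout the critical range.
\end{abstract}

\section{Introduction}

Given graphs $G,H_1,\dots,H_r$, we write $G\to(H_1,\dots,H_r)$ if each $r$-colouring of $E(G)$ contains, for some $i$, a copy of $H_i$ in colour $i$. When every $H_i$ equals $H$ we write $G\to(H)_r$. This paper asks exactly when the binomial random graph $G_{n,p}$ acquires this property.

\subsection{The order of the threshold}

For a graph $H$ containing a cycle, let
\[
m_2(H):=\max\Big\{\frac{e(J)-1}{v(J)-2}:J\subseteq H,\ v(J)\ge3\Big\}.
\]
We call $H$ \emph{strictly $2$-balanced} if only $J=H$ attains the maximum.

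\begin{thm}[R\"odl and Ruci\'nski \cite{rr1,rr2}]\label{thm:rr}
Let $r\ge2$ and let $H$ contain a cycle. There are $b,B>0$ such that $\PP[G_{n,p}\to(H)_r]$ tends to $0$ if $p\le bn^{-1/m_2(H)}$ and to $1$ if $p\ge Bn^{-1/m_2(H)}$.
\end{thm}

Kohayakawa and Kreuter \cite{kk} conjectured an extension to tuples $(H_1,\dots,H_r)$, whose $1$-statement was proved by Mousset, Nenadov and Samotij \cite{mns}. Hyde \cite{hyde}, developing the method of \cite{msss}, reduced the $0$-statement to a deterministic problem. This reduction was strengthened in \cite{bhh,ksw}, and Christoph, Martinsson, Steiner and Wigderson \cite{cmsw} completed the proof. What these results leave open is the range between $b$ and $B$.

\subsection{The threshold constant}

Friedgut, R\"odl, Ruci\'nski and Tetali \cite{frrt} proved that $G_{n,p}\to(K_3)_2$ has a sharp threshold. Schacht and Schulenburg \cite{ss} treated strictly $2$-balanced nearly bipartite graphs in two colours. Friedgut, Kuperwasser, Samotij and Schacht \cite{fkss} extended this to any number of colours and to a class that also contains all cliques.

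These theorems place the threshold at $c(n)n^{-1/m_2(H)}$ for a function $c(n)\in[b,B]$, which they neither identify nor show to converge. The authors of \cite{fkss} ask whether it converges, and Conlon's survey \cite{conlon} describes the true form of the threshold as wide open. At this density, exact exponential rates were recently found for the probability of containing no copy of $H$ \cite{jpps,kp}. Those results do not address the optimisation over all colourings of a typical graph.

\subsection{Norming graphs and random hypergraphs}

Let $t(H,W)$ be the homomorphism density of $H$ in a bounded symmetric kernel $W$. Following Hatami \cite{hatami}, $H$ is \emph{weakly norming} if $W\mapsto t(H,|W|)^{1/e(H)}$ is a norm. Such graphs are bipartite. Examples are the even cycles, the graphs $K_{s,t}$ with $s,t\ge2$ and the hypercubes $Q_d$ with $d\ge2$, all of which are strictly $2$-balanced. Many further weakly norming graphs were found by Conlon and Lee \cite{cl}.

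Let $\cH_k(L,\alpha)$ be the hypergraph on $L$ vertices whose edges are a Poisson number, with mean $\alpha L$, of independent uniformly random $k$-sets. It is \emph{$r$-colourable} if some $r$-colouring of its vertices has no monochromatic edge. Our main result is the following.

\begin{thm}\label{thm:main}
Let $r\ge2$ and let $H$ be a strictly $2$-balanced weakly norming graph with $k$ edges that contains a cycle. There is $\alpha_{k,r}\in(0,\infty)$ such that, with probability tending to $1$, the hypergraph $\cH_k(L,\alpha)$ is $r$-colourable if $\alpha<\alpha_{k,r}$ and is not $r$-colourable if $\alpha>\alpha_{k,r}$. Set
\[
c_{H,r}:=\big(\tfrac12|\Aut(H)|\,\alpha_{k,r}\big)^{1/(k-1)}.
\]
Then for every $\eps>0$,
\[
\lim_{n\to\infty}\PP[G_{n,p}\to(H)_r]=
\begin{cases}
0&\text{if }p\le(1-\eps)\,c_{H,r}\,n^{-1/m_2(H)},\\
1&\text{if }p\ge(1+\eps)\,c_{H,r}\,n^{-1/m_2(H)}.
\end{cases}
\]
\end{thm}

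For example, $G_{n,p}\to(C_4)_r$ has its threshold at $(4\alpha_{4,r})^{1/3}n^{-2/3}$. In general, $G_{n,p}$ becomes Ramsey when the number of copies of $H$ divided by the number of edges passes $\alpha_{k,r}$, a value that depends on $H$ only through $e(H)$. Estimates for hypergraph colouring, such as $\alpha_{k,2}=2^{k-1}\ln2-O(1)$ \cite{am}, therefore apply directly to the Ramsey problem.

The convergence of the hypergraph threshold for $r=2$ is a recent theorem of Zakharov \cite{zak}. We prove what we need about $\cH_k(L,\alpha)$ because we require a stronger statement.

Write $\mono(G)$ for the least number of monochromatic copies of $H$ in an $r$-colouring of $E(G)$. For a hypergraph $\cH$, write $\mono(\cH)$ for the least number of monochromatic edges in an $r$-colouring of its vertices.

\begin{thm}\label{thm:mult}
Let $H$, $k$ and $r$ be as in Theorem~\ref{thm:main}. For each $\alpha>0$ the limit $\varphi(\alpha):=\lim_{L}\E\mono(\cH_k(L,\alpha))/L$ exists, and it is positive if and only if $\alpha>\alpha_{k,r}$. If $p=cn^{-1/m_2(H)}$, then
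\[
\frac{\mono(G_{n,p})}{p\binom n2}\longrightarrow\varphi\Big(\frac{2c^{k-1}}{|\Aut(H)|}\Big)\quad\text{in probability.}
\]
\end{thm}

Our results do not cover cliques or asymmetric pairs; see Section~\ref{sec:conc}.

\section{Overview of the proof of Theorem~\ref{thm:main}}

Regard the edges of $G_{n,p}$ as variables and the copies of $H$ as constraints. Unlike in $\cH_k(L,\alpha)$, the constraints are determined by the positions of the variables, and a colouring can exploit this geometry. We show in two stages that the geometry has no effect.

\subsection{Approximate colourings}

We use the interpolation method \cite{gt,fl,bgt}, which exchanges constraints of one kind for another and controls the sign of the change in free energy. We first show that the copies of $H$ that are currently switched off are distributed as a dense model predicts (Lemma~\ref{lem:poisson}). Sidorenko's inequality then shows that $G_{n,p}$ is no easier to colour than the random hypergraph.

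For the converse we would like to split the system into small independent pieces, but $G_{n,p}$ has no small pieces with enough copies of $H$. The main new step is to move the edges, one at a time and at negligible cost, until they form a union of randomly placed cliques. The norming property then lets us replace the copies of $H$ that run across cliques by copies inside cliques. Each clique is compared with random hypergraphs by the AM--GM inequality, much as Bates and Sohn \cite{bs} compare multi-species and single-species spin glasses.

\subsection{Exact colourings}

Interpolation loses $o(n^2p)$ constraints, and we need to lose none. We allow $j$ edges to remain uncoloured, impose random restrictions as time passes, and show that reducing $j$ from $\delta n^2p$ to $0$ barely changes how long a colouring survives.

Bounding the delay caused by one variable in terms of the time that fresh constraints need to destroy all solutions is an idea from OpenAI's resolution of the satisfiability conjecture; see \cite{gam,zak}. In $G_{n,p}$ the constraints at a new edge are far from independent. We deal with this by precolouring a sparse random set of edges and using small-set expansion.

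\section{Organisation of paper}

Section~\ref{sec:not} collects notation and tools, and Section~\ref{sec:hyp} treats random hypergraphs. Section~\ref{sec:block} introduces the models through which we interpolate, and Section~\ref{sec:int} carries out the interpolation. In Section~\ref{sec:exact} we pass from approximate to exact colourings. We deduce the main theorems in Section~\ref{sec:proof} and close with some remarks in Section~\ref{sec:conc}.

\section{Notation, density measures and useful results}\label{sec:not}

Fix $H$ and $r$ as in Theorem~\ref{thm:main} and a constant $c>0$. Put
\[
k:=e(H),\quad v:=v(H),\quad \theta:=\frac{v-2}{k-1},\quad p:=cn^{-\theta},\quad N:=p\binom n2,\quad \alpha:=\frac{2c^{k-1}}{|\Aut(H)|},
\]
and $G:=G_{n,p}$. The expected number of copies of $H$ in $G$ is $(\alpha+o(1))N$. We have $\theta<1$ and $k\ge4$, the minimum degree of $H$ is at least $2$, and every graph $H-e$ has two disjoint edges. The letter $C$ denotes constants that may change from line to line, and a.a.s.\ means with probability tending to $1$.

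For a graph $F$ let $\lambda(F):=v(F)-\theta e(F)$, and put $a:=2-\theta=\lambda(K_2)=\lambda(H)$. Since $H$ is strictly $2$-balanced, there is $0<\kappa\le1-\theta$ with
\begin{equation}\label{eq:bal}
\lambda(J)\ge a+\kappa\qquad\text{for all }J\subsetneq H\text{ with }v(J)\ge3.
\end{equation}

Let $\Gamma_0\subseteq\Gamma$ be fixed graphs, and condition on the presence of a given copy of $\Gamma_0$ in $G$. Let $Y$ count its extensions to an embedding of $\Gamma$. Adding extensions one at a time gives the standard bound
\begin{equation}\label{eq:ext}
\E Y^m=O\Big(\max_{\Gamma_0\subseteq S\subseteq\Gamma}n^{m(\lambda(\Gamma)-\lambda(S))}\Big)\qquad\text{for each fixed }m.
\end{equation}

A \emph{kernel} on $[n]$ is a symmetric function on $[n]^2$. Inner products and the cut norm $\|\cdot\|_\square$ are normalised by $n^2$, and $\bar g$ is the mean of $g$. If each edge $e$ of $\Gamma$ carries a kernel $h_e$, then $t(\Gamma;h)$ is the average of $\prod_eh_e(\phi(e))$ over injections $\phi:V(\Gamma)\to[n]$. For $[0,1]$-valued kernels, this density changes by at most $\sum_e\|h_e-h'_e\|_\square+o(1)$ when $h$ is replaced by $h'$.

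We use the norming property only through the fact that $t(H,\cdot)$ is convex on nonnegative kernels. Averaging over vertex permutations, this implies Sidorenko's inequality $t(H,g)\ge\bar g^{\,k}-o(1)$.

We also use the weak regularity lemma \cite{fk} and the next two results.

\begin{thm}[Dense model theorem \cite{gowers,rttv}]\label{thm:dm}
For every $\eps>0$ there are $K$ and $\eps'>0$ with the following property. Let $\mathcal F$ be a family of $[-1,1]$-valued functions on a finite set, and let $\nu\ge0$ satisfy $|\langle\nu-1,\phi\rangle|\le\eps'$ whenever $\phi$ is a product of at most $K$ members of $\mathcal F$. Then for every $0\le f\le\nu$ there is $0\le g\le1$ with $|\langle f-g,\phi\rangle|\le\eps$ for all $\phi\in\mathcal F$.
\end{thm}

\begin{lem}[\cite{rr1}]\label{lem:det}
If $F\to(H)_2$, then $F$ has a subgraph $F'$ with $\lambda(F')<0$.
\end{lem}

The \emph{incidence graph} of a family of copies of $H$ joins each copy to its $k$ edges. The family is \emph{connected} if this graph is, and its \emph{excess} is the cyclomatic number of this graph. The next lemma is proved by the growing procedure familiar from \cite{msss,ns,hyde}.

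\begin{lem}\label{lem:fam}
There are constants $q$ and $C_0$ such that the following hold.
\begin{enumerate}
\item[(i)] For fixed $s$, the expected number of connected families of $s$ copies in $G$ is at most $C_0^sN+o(N)$. The expected number with positive excess is $o(N)$.
\item[(ii)] A.a.s.\ every connected family of at most $\ln n$ copies in $G$ has excess at most $q$.
\item[(iii)] For every $\eps>0$ there is $\mu>0$ such that, if edges are marked independently with probability at most $\mu$, then a.a.s.\ every connected family of at most $\ln n$ copies contains fewer than $\eps\ln n$ marked edges.
\end{enumerate}
\end{lem}

\begin{proof}
Grow the union $F$ of the family from one copy. Whenever some copy not contained in $F$ shares an edge and at least three vertices with $F$, add such a copy; this is a \emph{degenerate} step. Otherwise add any copy that shares an edge with $F$ and is not contained in it; this is a \emph{pendant} step. Pendant steps preserve $\lambda(F)$, and by \eqref{eq:bal} degenerate steps reduce it by at least $\kappa$.

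Suppose that there are $y$ degenerate steps. Consider a copy $Q$ in the family that is never added, and the step at which it becomes contained in $F$. Just before the latest pendant step (or the start), $Q$ had at most one edge in $F$. So at least $k-1$ of its edges, which span $V(Q)$, lie in the copies added from that step on. If only the pendant copy had been added, $Q$ would equal it. Hence $V(Q)$ lies within the degenerate copies and their immediate predecessors. There are at most $(2yv)^v$ such $Q$, and so the excess is at most $k(y+(2yv)^v)$. In particular it is $0$ when $y=0$.

With $s$ steps, $y$ of them degenerate, there are at most $C^ss^{Cy}$ possibilities for $F$ up to isomorphism. Indeed, the pendant copies form a forest, and each degenerate copy is described by at most $v$ earlier vertices. Each possibility occurs at most $C^sn^{a-\kappa y}$ times in expectation. This proves (i).

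For $s\le\ln n$ we have $C^s\le n^{O(1)}$. Stopping at the $y_0$-th degenerate step, for a large constant $y_0$, shows that a.a.s.\ $y<y_0$ for all these families, which proves (ii). For (iii), the marked edges contribute a further factor of at most $2^{k\ln n}\mu^{\eps\ln n}$.
\end{proof}

\section{Random hypergraphs}\label{sec:hyp}

Let $\cH_k(L,\alpha,\gamma)$ be $\cH_k(L,\alpha)$ together with a Poisson number, with mean $\gamma L$, of uniformly random edges of size $2$. By the Efron--Stein inequality, $\mono(\cH_k(L,\alpha,\gamma))$ has variance $O(L)$ and $\mono(G)$ has variance $O(N)$.

\begin{prop}\label{prop:hyp}
Suppose that $\alpha<\alpha'$ and $\E\mono(\cH_k(L,\alpha'))=o(L)$. Then $\cH_k(L,\alpha)$ is a.a.s.\ $r$-colourable, and there is $\gamma>0$ with $\E\mono(\cH_k(L,\alpha,\gamma))=o(L)$.
\end{prop}

\begin{proof}
Let the $2$-edges be present from the start, and let $k$-edges arrive at rate $1$ during the interval $[0,\alpha'L]$. Fix $j\ge0$. A \emph{solution} at time $t$ colours all but at most $j$ vertices so that no edge present is entirely of one colour. Let $T=T_j$ be the supremum of the times at which a solution exists, or $0$ if there is no such time.

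A \emph{ban} is a set of $1$ or $k-1$ vertices together with a colour; it forbids giving this colour to the whole set. A \emph{system of order $m$} is obtained by removing at most $m$ vertices with their edges, and then imposing at most $m$ bans, of prescribed sizes and colours, on independent uniformly random sets. For $t<T$ let $\rho_t$ be the maximum, over colours, of the proportion of vertices that have this colour in every solution. Note that $\rho_t$ is nondecreasing. A further random ban of size $1$ reduces $T$ on average by at most $\int_0^T\rho_t\,dt$, and one of size $k-1$ by at most $\int_0^T\rho_t^2\,dt$.

Let $X(m)$ be the maximum of $\E\int_0^T\rho_t\,dt$ over systems of order $m$. We claim that, for small $\gamma$ and uniformly in $j$ and $L$,
\begin{equation}\label{eq:X}
X(m)\le C(1+m).
\end{equation}
This is trivial for $m>L/2$, so let $m\le L/2$. Once $\rho_t\ge x\ge4k/L$, the arriving edges destroy all solutions at rate at least $x^k/C$. Hence
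\begin{equation}\label{eq:rho2}
\E\int_0^T\rho_t^2\,dt\le xX(m)+Cx^{-k}.
\end{equation}

The mean of $\int_0^T\rho_t\,dt$ is at most the sum, over colours $i$, of the mean reduction in $T$ caused by banning $i$ at a random vertex $w$. The vertex $w$ lies in an existing ban with probability $O(m/L)$, and this contributes $O(m)$. Otherwise remove $w$, which cannot decrease $T$, and choose a colour $i'\ne i$. For each edge through $w$ that ever arrives, ban $i'$ on its other vertices. Any solution of the resulting system extends by giving $w$ colour $i'$. The new bans are independent and uniform. There are $d_k$ of size $k-1$ and $d_2$ of size $1$, where $d_k$ and $d_2$ are Poisson with means at most $k\alpha'$ and $2\gamma$. Adding them one at a time, with $m':=m+1+d_k+d_2$, we obtain
\[
X(m)\le C(1+m)+r\,\E\big[d_k\big(xX(m')+Cx^{-k}\big)+d_2X(m')\big].
\]
Thus $\Xi:=\max_mX(m)/(1+m)$ satisfies $\Xi\le Cx^{-k}+C(x+\gamma)\Xi$. Taking $x$ and $\gamma$ to be small constants proves \eqref{eq:X}.

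A new $2$-edge $ww'$ is satisfied if we give $w$ colour $1$ as above and also ban colour $1$ at $w'$. By \eqref{eq:X}, it reduces $\E T$ by $O(1)$. Fix $\delta>0$. When $\gamma=0$, the hypothesis gives $T_{\lfloor\delta L\rfloor}=\alpha'L$ a.a.s. So in general $\E T_{\lfloor\delta L\rfloor}\ge(\alpha'-C\gamma-o(1))L$. For a small $\gamma$ that does not depend on $\delta$, it follows that $T_{\lfloor\delta L\rfloor}>\alpha L$ with probability at least $1/2$. By the Cauchy--Schwarz inequality applied to the degrees, a.a.s.\ any $\delta L$ vertices meet at most $C\sqrt\delta L$ edges. Since $\mono$ is concentrated and $\delta$ is arbitrary, the second assertion follows.

Now let $\gamma=0$, and let $D_j(w)$ be the increase in $T_j$ when $w$ is removed. As above, $D_j(w)$ is at most the sum of the reductions caused by $d_k$ successive bans of size $k-1$. If $D$ is one of these reductions and $1\le y\le\alpha'L$, then
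\[
\E(D-y)_+\le\E\int_0^{(T-y)_+}\rho_t^2\,dt\le C(1+d_k)\,y^{-1/(2k)}.
\]
Here we split the integral at $\rho_t=x:=y^{-1/(2k)}$, and use \eqref{eq:X} together with the exponential tail of the time spent above $x$. Taking $y=u/d_k$ gives $\E(D_j(w)-u)_+\le Cu^{-1/(2k)}$ for $u\ge1$.

If $T_j>T_{j-1}$, then a solution just before time $T_j$ has exactly $j$ uncoloured vertices, and each of them satisfies $D_{j-1}(w)\ge T_j-T_{j-1}$. Therefore
\[
\E(T_j-T_{j-1})\le u+C(L/j)\,u^{-1/(2k)}.
\]
Take $u=(L/j)^{1/2}$ and sum over $j\le\delta L$. This gives $\E(T_{\lfloor\delta L\rfloor}-T_0)\le C\delta^{1/(4k)}L$. As $\delta$ is arbitrary, a.a.s.\ $T_0>\alpha L$.
\end{proof}

\section{Block models}\label{sec:block}

\subsection{Definition}

Fix $m\ge2$ and rates $y_B\ge0$ for graphs $B$ on $[m]$, called \emph{shapes}, with $\sum_By_Be(B)=1$. For each $B$ take a Poisson number, with mean $y_BN$, of independent uniformly random injections $x:[m]\to[n]$. These are the \emph{blocks}. Each $ij\in E(B)$ gives a \emph{variable} with \emph{position} $x_ix_j$. Each variable independently receives a \emph{tag}, which is uniform in $\{1,\dots,J\}$ with probability $\mu$ and is $0$ otherwise.

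A \emph{copy} is a set of $k$ variables from $k$ different blocks whose positions form a copy of $H$. Each copy has a \emph{constraint}, which is a set of variables. If all its tags are $0$, the constraint is the whole copy. Otherwise, choose at random one of its variables with the least nonzero tag, and then choose at random two of its other variables with disjoint positions; these two form the constraint. Each copy is \emph{active} independently with probability $s$.

We also allow \emph{auxiliary} constraints of two kinds. The first is an independent Poisson process of subsets inside each block, with fixed rates. The second is a Poisson number of occurrences of each ordered $k$-tuple of variables, with a common mean $O(N^{1-k})$.

Fix $\beta>0$. An $r$-colouring of the variables has weight $e^{-\beta V}$, where $V$ is the number of active or auxiliary constraints that are monochromatic. Let $Z$ be the total weight. We write $\langle\cdot\rangle$ for the average over independent colourings $\sigma^1,\sigma^2,\dots$ drawn with probability proportional to weight.

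If every block is a single edge, the positions can be coupled with $G$ so as to differ in $o(N)$ variables, which meet $o(N)$ copies in expectation. We therefore identify this model with $G$.

For a set $A$ of variables, let $f_A(x,y)$ be $p^{-1}$ times the number of variables of $A$ with position $xy$. There are $\Theta(N)$ blocks and only $4^n$ cuts. So Bernstein's inequality shows that the following holds a.a.s.\ whenever $y_B>0$.
\begin{equation}\label{eq:equi}
\parbox{0.85\textwidth}{For each $ij\in\binom{[m]}2$, the normalised kernel of the pairs $x_ix_j$, taken over the blocks of shape $B$, is within $n^{-\Omega(1)}$ of $1$ in cut norm.}
\end{equation}

\subsection{A counting lemma}

Call $\Gamma$ \emph{light} if $\lambda(F)>a$ for every $F\subseteq\Gamma$ with at least three vertices. The next lemma is a case of the transference principle of Conlon and Gowers \cite{cg}. Because we are polynomially above the threshold for $\Gamma$, their method gives a short proof.

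\begin{lem}\label{lem:count}
For every light $\Gamma$ and $\eps>0$ there is $\eps'>0$ such that a.a.s.\ the following holds. For each $e\in E(\Gamma)$ let $g_e$ be a $[0,1]$-valued kernel, and let $h_e$ be either $g_e$ or a kernel $f_A$ with $\|f_A-g_e\|_\square\le\eps'$. Then $|t(\Gamma;h)-t(\Gamma;g)|\le\eps$.
\end{lem}

\begin{proof}
First let $\nu_e$, for $e\in E(\Gamma)$, be the kernels of independent Poisson multigraphs of density $\Theta(p)$, normalised to have expectation $1$. Fix $e$. A \emph{dual} is a function $D(x,y)$ obtained as the symmetrised density of $\Gamma-e$ with the ends of $e$ placed at $x$ and $y$, where each other edge $e'$ carries a kernel $0\le h_{e'}\le\nu_{e'}+1$.

Let $p'=n^{-\eta}p$ for a small $\eta>0$. Replace each $h_{e'}$ by $1/p'$ times an independent Poisson multigraph of intensity $p'h_{e'}$. This gives an unbiased estimate of $D(x,y)$. Its variance is largest when every $h_{e'}$ equals $\nu_{e'}+1$, and then its expectation is
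\[
O\Big(\sum_Fn^{2-v(F)}(p')^{1-e(F)}\Big)=o(1).
\]
Here $F$ ranges over the subgraphs of $\Gamma$ containing $e$ and another edge, and we have used lightness. The same calculation shows that the largest dual is within $o(1)$ of the constant $2^{e(\Gamma)-1}$ in mean square.

These quantities are independent of $\nu_e$. So a.a.s., in the $L^1$ norm with weight $\nu_e+1$, every dual is within $o(1)$ of its truncation at $2^{e(\Gamma)}$. It is also within $o(1)$ of a truncated dual built from multigraphs with $O(p'n^2)$ edges. The latter functions belong to a deterministic family of size $e^{o(N)}$. By Bernstein's inequality and a union bound, a.a.s.\ $\langle\nu_e-1,\phi\rangle=o(1)$ for every product $\phi$ of boundedly many truncated duals and symmetrised cut indicators.

By Theorem~\ref{thm:dm}, every $0\le f\le\nu_e$ now has a $[0,1]$-valued model that is arbitrarily close to it against all duals and in cut norm. Replacing kernels by their models one edge at a time proves the analogue of the lemma for kernels bounded by the $\nu_e$.

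For a block model, split the blocks at random into $K$ groups. The variables with a given group, shape and pair $ij$ form a Poisson multigraph, and different groups are independent. Expand $t(\Gamma;h)$ accordingly. The first part applies to each term in which all groups are different.

The remaining terms have total expectation $O(1/K)+o(1)$, even when $A$ consists of all variables. Indeed, the configurations in which the individual blocks supply the subgraphs $F_1,F_2,\dots$ of $\Gamma$ contribute $O(n^{\sum_i(a-\lambda(F_i))})$. This is $o(1)$ unless each $F_i$ is a single edge. Letting $K\to\infty$ finishes the proof.
\end{proof}

\subsection{The copies at a random pair}

Fix $\ell$. The \emph{type} of a variable consists of its tag and its colours in $\sigma^1,\dots,\sigma^\ell$. Let $f_z$ be the kernel of the variables of type $z$.

We need dense models that do not depend on any one block. Sample each block independently with probability $1/\ln n$, and apply the weak regularity lemma to the typed sample, using a partition $\mathcal P$ of $[n]$ with at most $\ln n$ parts. On each pair of parts, let $g_z$ be the proportion of sampled variables that have type $z$. Then $g_z\ge0$ and $\sum_zg_z=1$. Bernstein's inequality, applied to the sampling, shows that a.a.s.
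\begin{equation}\label{eq:model}
\|f_z-g_z\|_\square=o(1),\qquad\langle f_z-g_z,\Theta\rangle=o(1)\ \text{ for all bounded $\mathcal P$-step kernels }\Theta.
\end{equation}

A \emph{page} at $xy$ is a set of $k-1$ variables that would form a copy with a variable of a new block placed at $xy$. We attach to it the random choices, including activity, that this copy would use. Its \emph{description} $D$ records its isomorphism class as a graph rooted at $(x,y)$, together with the types of its variables and these choices. Let $h_{xy}(D)$ be the number of pages with description $D$ predicted by the kernels $g_z$. This is a constant multiple of a rooted homomorphism density of a graph $H-e$. It is a $\mathcal P$-step function of $(x,y)$, and $\sum_Dh_{xy}(D)=k\alpha$.

Now add one extra block $x$, of any shape $B$ (possibly edgeless), at a uniformly random place, and fix a pair $ij$. A page at $x_ix_j$ that is formed by the other blocks is \emph{spare} if $ij\notin E(B)$ or if the page is inactive.

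\begin{lem}\label{lem:poisson}
In the model with the extra block, let $X$ count the spare pages of each description, let $h$ list the corresponding values $h_{x_ix_j}(D)$, and let $z$ list the types of the variables of the extra block. Let $X'$ consist of independent Poisson variables with means $h$. Then $X$ has bounded second moments, and for every bounded continuous $\Phi$,
\[
\E\langle\Phi(X,z,h)\rangle=\E\langle\Phi(X',z,h)\rangle+o(1).
\]
\end{lem}

\begin{proof}
Let $\omega$ be the model without the extra block. First fix $K\ge\ell$ arbitrary colourings of $\omega$, and consider the pages at the pairs of a uniformly random $x$, described with respect to all $K$ colourings.

By \eqref{eq:bal}, a bounded configuration can be extended by a further page in $O(1)$ ways in expectation, and in $o(1)$ ways if the page overlaps it properly outside the roots. As in Lemma~\ref{lem:fam}, disjoint pages contain no further page in their union. Thus the page counts have bounded moments, and tuples of pages that share a non-root vertex or a block contribute $o(1)$ to their factorial moments.

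The remaining tuples are copies of graphs $\Gamma$ that consist of the roots and internally disjoint pages. Such a graph is light. Indeed, a piece of a page adds a nonnegative amount to $\lambda$ over the roots it contains, so a subgraph with two or more roots has $\lambda\ge2$. For a subgraph with at most one root and at least three vertices, \eqref{eq:bal} gives $\lambda\ge a+\kappa$.

Hence Lemma~\ref{lem:count} evaluates all joint moments of $h$ and the falling factorials of the page counts. We apply it with the dense models for $K$ colourings, whose marginals are close in cut norm to the $g_z$. The moments are asymptotically those of independent Poisson variables with bounded random means, where the means for the spare pages sum, over the colours in the last $K-\ell$ colourings, to $h$. Put $\Phi^\circ(X,z,h):=\Phi(X,z,h)-\E_{X'}\Phi(X',z,h)$. By the method of moments,
\begin{equation}\label{eq:orth}
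\E_x\big[\Psi\,\Phi^\circ(X,z,h)\big]=o(1)
\end{equation}
for each fixed $z$ and each bounded function $\Psi$ of the counts of active pages at the edges of the block. This holds uniformly in the $K$ colourings, for $\omega$ outside an event of probability $o(1)$.

Let $W(\sigma,\zeta)$ be the weight of the constraints that meet the extra block, when $\omega$ has colouring $\sigma$ and the block has colouring $\zeta$. With probability $1-o(1)$ the extra block is not sampled, and then the kernels $g_z$ depend only on $\omega$ and its colourings. Up to $o(1)$, therefore,
\[
\E\langle\Phi^\circ\rangle=\E\,\frac{\big\langle\sum_{\zeta^1,\dots,\zeta^\ell}\Phi^\circ\prod_{b\le\ell}W(\sigma^b,\zeta^b)\big\rangle_\omega}{\big\langle\sum_\zeta W(\sigma,\zeta)\big\rangle_\omega^{\,\ell}}.
\]
At an arbitrarily small cost we may restrict to the event that at most $d$ constraints meet the block. The average in the denominator then lies in a compact subinterval of $(0,\infty)$, on which we approximate $y\mapsto y^{-\ell}$ uniformly by a polynomial. Each power of this average is an average over additional colourings of $\omega$. We are left with boundedly many terms of the form \eqref{eq:orth}, since the tags of the block and the auxiliary constraints meeting it are independent of $x$ and of the pages.
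\end{proof}

\section{Interpolation}\label{sec:int}

Give the edges of $G$ tags as in Section~\ref{sec:block}, and let $\mono^*(G)$ be the least number of monochromatic constraints when all copies are active. If $\mu=0$, this is $\mono(G)$.

\begin{prop}\label{prop:upper}
We have $\E\mono(G)\ge\E\mono(\cH_k(\lfloor N\rfloor,\alpha))-o(N)$.
\end{prop}

\begin{prop}\label{prop:lower}
Let $\gamma:=k^3\alpha\mu$. Then, for every $J$,
\[
\limsup_{n\to\infty}\frac{\E\mono^*(G)}{N}\le\liminf_{L\to\infty}\frac{\E\mono(\cH_k(L,\alpha,\gamma))}{L}.
\]
\end{prop}

In a model with $L$ variables, $-\beta^{-1}\ln Z$ is within $\beta^{-1}L\ln r$ of the least number of monochromatic constraints. It therefore suffices to compare the values of $\E\ln Z$ for each fixed $\beta$. Sampling the edges of $\cH_k(L,\alpha,\gamma)$ with repeated vertices allowed affects $O(1)$ edges in expectation, so we may do so freely.

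Put $b:=1-e^{-\beta}$. Call a set of variables \emph{$\ell$-monochromatic} if all its members have the same colour vector $\xi\in[r]^\ell$ under $(\sigma^1,\dots,\sigma^\ell)$. Adding a constraint $Q$ changes $\ln Z$ by
\begin{equation}\label{eq:series}
\ln\big(1-b\langle\mathbf 1[Q\text{ is monochromatic}]\rangle\big)=-\sum_{\ell\ge1}\frac{b^\ell}{\ell}\big\langle\mathbf 1[Q\text{ is $\ell$-monochromatic}]\big\rangle.
\end{equation}
Every derivative below is bounded uniformly by a constant times the number of variables. So we may estimate it for fixed interior values of the parameter and fixed $\ell$, and then use dominated convergence. Let $g_\xi$ be the sum of the $g_z$ over the types with colour vector $\xi$.

\begin{lem}\label{lem:inactive}
Fix $s<1$. Let $I_\ell$ be the number of inactive copies whose constraint is $\ell$-monochromatic, divided by $1-s$. Then
\[
\E\langle I_\ell\rangle\le\alpha N\,\E\Big\langle\sum_\xi\big(t(H,g_\xi)+k^3\mu\,\bar g_\xi^{\,2}\big)\Big\rangle+o(N),
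\]
with equality when $\mu=0$.
\end{lem}

\begin{proof}
Count each inactive copy once from each of its $k$ variables. By the Mecke formula, a sum over blocks is an expectation over an extra block. So by Lemma~\ref{lem:poisson}, we may replace the number of inactive pages with description $D$ at a variable with position $xy$ by $h_{xy}(D)$. As this is a step function, \eqref{eq:model} lets us replace $f_z$ by $g_z$ at that variable too.

Thus $\E\langle I_\ell\rangle/(\alpha N)$ is, up to $o(1)$, the probability that the constraint is $\ell$-monochromatic when $H$ is placed at random and its edges receive independent types according to $g$. Untagged copies contribute at most $\sum_\xi t(H,g_\xi)$, with equality when $\mu=0$. For tagged copies there are at most $k^3$ ways to choose the tagged edge and the two disjoint edges of the constraint. The kernel of the tagged variables is close to the constant $\mu$ in cut norm, so each choice contributes at most $\mu\sum_\xi\bar g_\xi^{\,2}+o(1)$.
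\end{proof}

Note that the derivative of $\E\ln Z$ with respect to the activation probability $s$ is $-\sum_\ell(b^\ell/\ell)\E\langle I_\ell\rangle$.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Use single-edge blocks with $\mu=0$, and add each ordered $k$-tuple of variables as an auxiliary constraint with mean $(1-s)\alpha N^{1-k}$. At $s=1$ we have $G$. At $s=0$ we have the random hypergraph, on $N+o(N)$ vertices. By \eqref{eq:series}, Lemma~\ref{lem:inactive} and Sidorenko's inequality,
\[
\frac{d}{ds}\E\ln Z=\alpha N\sum_\ell\frac{b^\ell}{\ell}\,\E\Big\langle\sum_\xi\big(\bar g_\xi^{\,k}-t(H,g_\xi)\big)\Big\rangle+o(N)\le o(N).\qedhere
\]
\end{proof}

We prove Proposition~\ref{prop:lower} through three claims. Put $M:=\binom m2$. Let $\mathcal K$ be the model in which all blocks have shape $K_m$, all copies are active, and there are no auxiliary constraints.

\begin{claim}\label{cl:move}
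For fixed $m$, we have $\E\ln Z(G)=\E\ln Z(\mathcal K)+o(N)$.
\end{claim}

\begin{proof}
Order the edges of $K_m$, and let $B_j$ consist of the first $j$ of them. Start with single-edge blocks, and designate a population of mean size $N/M$ as the \emph{main} blocks. For $j=2,\dots,M$ in turn, gradually change the shape of the main blocks from $B_{j-1}$ to $B_j$, while reducing the mean number of other blocks by $N/M$. This ends at $\mathcal K$.

During step $j$, the derivative of $\E\ln Z$ is $N/M$ times the difference of two expected gains. The first comes from adding the next edge to an extra block of shape $B_{j-1}$. The second comes from adding an edge to an extra edgeless block. We show that they differ by $o(1)$.

Each gain has the form $\E\ln\langle W\rangle$, where $W$ is the weight of the constraints through the new variable, summed over its colours. If there are $d$ spare pages, then $e^{-\beta d}\le W\le r$. Truncate $d$ and approximate the logarithm by a polynomial. Up to an arbitrarily small error, the gain becomes $\E\langle\Phi(X)\rangle$ for a bounded function $\Phi$, which is the same in both cases. By Lemma~\ref{lem:poisson}, this equals $\E\langle\Phi'(h_{x_ix_{i'}})\rangle+o(1)$, where $ii'$ is the new edge and $\Phi'(h):=\E\Phi(X')$.

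An extra block of shape $B_{j-1}$ is exchangeable with the main blocks of that shape, and adding it changes the law of the model by $o(1)$ in total variation. Since $\Phi'(h_{xy})$ is a bounded $\mathcal P$-step function, \eqref{eq:equi} lets us replace its average over these blocks by its average over all pairs $xy$. For the edgeless block the pair is uniformly random already, so the two gains agree up to $o(1)$.
\end{proof}

Let $\mathcal B_m$ be the following model. Its variables are the edges of $K_m$. Its constraints are a Poisson number, with mean $\alpha M$, of uniformly random copies of $H$, and a Poisson number, with mean $\gamma M$, of uniformly random pairs of variables.

\begin{claim}\label{cl:cut}
For every $\eps>0$, all large $m$ and then all large $n$, we have $\E\ln Z(\mathcal K)/N\ge\E\ln Z(\mathcal B_m)/M-\eps$.
\end{claim}

\begin{proof}
Activate copies with probability $s$, and give each block the constraints of $\mathcal B_m$ with their means multiplied by $1-s$. At $s=0$ the blocks are independent copies of $\mathcal B_m$. For a block $Q$, let $f_{Q,\xi}$ be the indicator kernel on $[m]$ of its variables with colour vector $\xi$. Let $\E_Q$ denote the average over blocks. By \eqref{eq:series} and Lemma~\ref{lem:inactive}, it suffices to prove that
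\[
\bar g_\xi^{\,2}\le\E_Q\bar f_{Q,\xi}^{\,2}+\eps'\qquad\text{and}\qquad t(H,g_\xi)\le\E_Q\,t(H,f_{Q,\xi})+\eps'
\]
for any given $\eps'>0$, once $m$ is large. The first inequality is Jensen's.

For the second, take a partition $V_1,\dots,V_K$ of $[n]$ such that $g_\xi$ is within $\eps'/(4k)$ in cut norm of its average $\tilde g$ over the pairs of parts. Here $K$ is bounded in terms of $\eps'$. Let $\eta$ be much smaller than $\eps'/K^2$, and let $m$ be large. In all but an $\eta$-proportion of the blocks, the proportions of vertices lying in the $V_i$ are within $\eta$ of $(|V_i|/n)_i$ in $\ell^1$. Since $N\gg n$, this holds a.a.s.\ for all partitions into $K$ parts simultaneously.

For such a block $Q$, average $f_{Q,\xi}$ over the permutations of its vertices that preserve the parts. By convexity, this does not increase the density of $H$. Transfer the resulting densities between parts to a step kernel $\tilde g_Q$ on $V_1,\dots,V_K$. Then $t(H,f_{Q,\xi})\ge t(H,\tilde g_Q)-O(\eta)$. By \eqref{eq:model}, the average of the $\tilde g_Q$ is within $O(K^2\eta)+o(1)$ of $\tilde g$ in $L^1$. A second application of convexity completes the proof.
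\end{proof}

\begin{claim}\label{cl:bundle}
For fixed $L$, we have $\liminf_{m}\E\ln Z(\mathcal B_m)/M\ge\big(\E\ln Z(\cH_k(L,\alpha,\gamma))-O(1)\big)/L$.
\end{claim}

\begin{proof}
Let $R\subseteq E(K_m)$ be random with density $1/L$. Take one \emph{simple} variable at each edge of $K_m$, and a \emph{bundle} of $L$ variables at each edge of $R$. Keep each simple variable with probability $1-t$ and each bundle variable with probability $t$, independently. Each $k$-set of kept variables whose positions form a copy of $H$, and each pair of kept variables, is a constraint with the same Poisson mean as in $\mathcal B_m$. At $t=0$ this is $\mathcal B_m$.

Let $\Delta(x,y)$ be the expected gain in $\ln Z$ from adding a new variable at $xy$ to the current system. Then
\[
\frac d{dt}\E\ln Z=\E\Big[\frac1{1-t}\sum_{\text{absent bundle variables}}\Delta-\frac1t\sum_{\text{absent simple variables}}\Delta\Big].
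\]
As $m\to\infty$, both sums are averages of $\Delta$ against bounded kernels that tend to $1$ in cut norm.

Truncating and expanding the logarithm as in Claim~\ref{cl:move}, we approximate $\Delta(x,y)$ uniformly by the $\langle\cdot\rangle$-average of a polynomial in the Poisson means of the new constraints. The means that depend on $(x,y)$ are rooted densities of graphs $H-e$ in bounded kernels. In a product of such densities the two roots are not adjacent. So once the other vertices are fixed, the integrand is a bounded function of $x$ times a bounded function of $y$. Hence both sums equal $\sum_{xy}\Delta(x,y)+o(M)$, and the derivative is $o(M)$.

At $t=1$ only the bundles remain. Let $u_\xi(e)$ be the proportion of the bundle at $e$ that has colour vector $\xi$. For a copy $e_1,\dots,e_k$ of $H$ in $R$, we have
\[
\sum_\xi\prod_{i}u_\xi(e_i)\le\frac1k\sum_i\sum_\xi u_\xi(e_i)^k.
\]
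By \eqref{eq:series} and interpolation, $\E\ln Z$ does not increase if we replace the constraints on this copy by constraints of the same total mean, each lying inside a random one of its $k$ bundles. The same argument moves the pair constraints inside bundles. With probability $1-o(1)$, every edge of $R$ lies in $(1+o(1))L^{1-k}$ times as many copies of $H$ in $R$ as in $K_m$. Each bundle therefore receives $k$-tuples and pairs with means $(\alpha+o(1))L$ and $(\gamma+o(1))L$. There are $(1+o(1))M/L$ bundles, and they are now independent.
\end{proof}

Proposition~\ref{prop:lower} follows from the three claims by letting $n$, $m$, $L$ and $\beta$ tend to infinity, in this order.

\section{Removing the last monochromatic copies}\label{sec:exact}

\begin{prop}\label{prop:exact}
Suppose that $\E\mono^*(G)=o(N)$ for all sufficiently small $\mu>0$ and all $J$. Then a.a.s.\ $G\not\to(H)_r$.
\end{prop}

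\subsection{Small sets of edges}

\begin{lem}\label{lem:small}
There are $\eta>0$ and a random variable $A=A(G)$ with $\E A^2=O(1)$ such that every $F\subseteq E(G)$ contains at most $An^2(|F|/N)^{1+\eta}$ copies of graphs of the form $H-e$.
\end{lem}

\begin{proof}
Fix $H':=H-e$ and two disjoint oriented edges $f_0,g_0$ of $H'$. Note that $\lambda(H')=2$, and put $D:=n^\theta$. Let $Y$ be the number of embeddings of $H'$ in $G$ that map $f_0$ and $g_0$ into $F$. It suffices to bound $Y$.

By \eqref{eq:bal} and \eqref{eq:ext}, at most $Dn^{-\kappa/2}$ embeddings have a given image of $f_0$, or of $g_0$, and use a given further vertex. For any fixed $K$, this fails with probability $O(n^{-K})$. On the failure event we let $A$ be a suitable fixed power of $n$.

Fix an even $\ell\ge a/\kappa$. Let $\Gamma$ be a chain of $\ell$ copies of $H'$, glued alternately along $g_0$ and $f_0$ and otherwise disjoint. Let $e_0,\dots,e_\ell$ be its first, gluing and last edges, in order. We claim that every induced subgraph $S\subseteq\Gamma$ containing $e_0$ and $e_\ell$ has $\lambda(S)\ge2a$.

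Let $S_i$ be the part of $S$ in the $i$-th copy, and let $I_i:=S\cap e_i$. Then
\[
\lambda(S)=\sum_{i=1}^\ell\lambda(S_i)-\sum_{i=1}^{\ell-1}\lambda(I_i).
\]
By \eqref{eq:bal}, we have $\lambda(S_i)\ge\max\{\lambda(I_{i-1}),\lambda(I_i)\}$, with $\kappa$ to spare when both $I_{i-1}$ and $I_i$ are nonempty. If some $I_i$ is empty, telescoping towards it from both ends gives $\lambda(S)\ge\lambda(I_0)+\lambda(I_\ell)=2a$. Otherwise $\lambda(S)\ge a+\ell\kappa\ge2a$. This proves the claim.

Let $Z(f,g)$ count the embeddings of $\Gamma$ whose end edges are the oriented edges $f$ and $g$ of $G$. By the claim and \eqref{eq:ext},
\[
\sum_{f,g}Z(f,g)^4=A_0^4\,N^2(D^\ell/N)^4,\qquad\text{where }\E A_0^4=O(1).
\]

The $Y$ embeddings form a bipartite multigraph with at most $4|F|$ vertices, namely the oriented images of $f_0$ and of $g_0$. It has a subgraph of minimum degree at least $d:=Y/(4|F|)$. If $d\le2\ell vDn^{-\kappa/2}$, we are done, because $D|F|=O(n^2|F|/N)$ and $|F|/N\ge n^{-2}$.

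Otherwise, let $F'$ be the set of images of $f_0$ in this subgraph. Walking greedily while avoiding the vertices already used, we find at least $|F'|(d/2)^\ell$ embeddings of $\Gamma$ with both ends in $F'$. By H\"older's inequality there are at most $|F'|^{3/2}A_0N^{-1/2}D^\ell$ of these. Thus $d\le2D\big(A_0^2\cdot2|F|/N\big)^{1/(2\ell)}$, as required.
\end{proof}

\subsection{Marked, pinned and free edges}

Two edges of $G$ are \emph{neighbours} if they lie in a common copy of $H$, and distances between edges refer to this relation. An edge is \emph{$i$-regular} if it lies in no connected family of at most $i$ copies that has positive excess. Put $R:=2q+3$, with $q$ as in Lemma~\ref{lem:fam}, and let $\tau>0$ be a small constant.

Give each edge $f$ an independent uniform time $u_f\in[0,1]$, and let $\omega$ denote $G$ together with these times.
\begin{itemize}
\item The edge $f$ is \emph{marked} at time $t$ if $u_f\le t$.
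\item A marked edge is \emph{pinned} if it is $(R-1)$-regular and none of its neighbours was marked before it.
\item An edge is \emph{free} at time $t$ if it is $R$-regular and no edge within distance $2$ of it, itself included, is marked at time $t$.
\end{itemize}

Let $S_t^j(\omega)$ be the set of partial $r$-colourings of $E(G)$ with no monochromatic copy of $H$ in which, at time $t$, every pinned edge has colour $2$, every uncoloured edge is free, and at most $j$ edges are uncoloured. This set decreases with $t$. Let $T_j$ be the supremum of the $t\in[\tau,2\tau]$ with $S_t^j\ne\emptyset$, or $\tau$ if there is no such $t$.

\begin{claim}\label{cl:start}
If $\tau$ is small enough, then for every $\delta>0$ we have $T_{\lfloor\delta N\rfloor}=2\tau$ a.a.s.
\end{claim}

\begin{proof}
We work at time $2\tau$. Give each marked edge $f$ the tag $\lceil Ju_f/(2\tau)\rceil$, so that $\mu=2\tau$. Take a colouring that attains $\mono^*(G)$, and recolour the pinned edges with colour $2$.

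A copy contains at most one pinned edge, which is then its earliest marked edge. So unless two of its edges have the same nonzero tag, its constraint avoids the pinned edge, and the copy is not monochromatic if its constraint was not. In expectation, only $O(N/J)$ copies have two equal nonzero tags. As $J$ is arbitrary, a.a.s.\ some colouring $\chi$ respects the pinned edges and has $o(N)$ monochromatic copies.

Let $\mathcal U$ be the family of copies with no free edge. Each edge of such a copy has a \emph{witness}: a connected family of at most $R$ copies that contains it and has either a marked edge or positive excess.

Consider a path through $s$ copies in the incidence graph of $\mathcal U$, and add a witness for each of the $s-1$ edges on the path. This gives a connected family of at most $(R+1)s$ copies. If its excess is at most $q'$, then it contains at least
\begin{equation}\label{eq:marks}
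\frac{s-1}{(q'+1)(4R+1)}-q'
\end{equation}
marked edges. To see this, note that some $q'$ nodes meet all cycles of its incidence graph. So each of the $s-1$ edges is within distance $2R$, in that graph, of one of these nodes or of a marked edge. A breadth-first tree of depth $2R$ meets the path in at most $q'+1$ segments, each of length at most $4R$. This gives \eqref{eq:marks}.

We next show that a.a.s.\ there is a colouring that respects the pinned edges and makes no member of $\mathcal U$ monochromatic. Otherwise, let $\mathcal O\subseteq\mathcal U$ be a minimal subfamily with no such colouring; it is connected. If a copy in $\mathcal O$ had two edges lying in no other copy of $\mathcal O$, we could give them colours $1$ and $2$, since at most one of them is pinned. So each copy in $\mathcal O$ has at least $k-1\ge3$ shared edges, and the excess of $\mathcal O$ is greater than $|\mathcal O|/2$.

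If $|\mathcal O|\le\ln n$, then Lemma~\ref{lem:fam}(ii) gives $|\mathcal O|\le2q$. So no edge of $\mathcal O$ is $(R-1)$-regular, and none is pinned. The union of $\mathcal O$ is then a graph $F$ of bounded size with $F\to(H)_2$. By Lemma~\ref{lem:det}, a.a.s.\ $G$ contains no such graph.

If $|\mathcal O|>\ln n$, run a depth-first search on its copies and shared edges until $\lfloor\ln n\rfloor$ copies have been found. Each completed leaf yields a new cycle, so the search tree has at most $q+1$ leaves. It therefore contains a path through $\lfloor\ln n/((q+2)(R+1))\rfloor$ copies. For small $\tau$, \eqref{eq:marks} with $q'=q$ now contradicts Lemma~\ref{lem:fam}(iii).

Use this colouring to recolour each component of $\mathcal U$ that contains a copy monochromatic under $\chi$. Then uncolour a free edge in each copy outside $\mathcal U$ that is monochromatic under $\chi$ or meets a recoloured component. The result lies in $S_{2\tau}^j$ for some $j$, which it remains to bound.

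Fix $s$. A copy in a recoloured component either is within distance $s$ of a copy monochromatic under $\chi$, or starts a path through $s$ copies of $\mathcal U$. By Lemma~\ref{lem:fam}(i), balls of bounded radius have bounded mean square size. So by the Cauchy--Schwarz inequality, the copies of the first kind and the copies meeting them number $o(N)$. By Lemma~\ref{lem:fam}(i) and \eqref{eq:marks} with $q'=0$, the expected number of copies of the second kind is at most $C2^{-s}N+o(N)$, provided that $\tau$ is smaller than a constant independent of $s$. These meet at most $C2^{-s/2}N+o(N)$ copies in expectation. As $s$ is arbitrary, $j=o(N)$ in probability.
\end{proof}

\subsection{The cost of colouring one more edge}

\begin{claim}\label{cl:gap}
There is $\eta'>0$ such that, for all $j\ge1$ and $u>0$,
\[
\E(T_j-T_{j-1})\le u+Cj^{-1}(uN)^{-\eta'},
\]
where $C$ may depend on $\tau$.
\end{claim}

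\begin{proof}
Write $S_s:=S_s^{j-1}$. For $s\in[\tau,2\tau]$ with $S_s(\omega)\ne\emptyset$, let $K_s(\omega)$ be the set of unmarked edges with no marked neighbour whose marking would make $S_s$ empty. For all other $s$ put $K_s:=\emptyset$.

Unmarked edges become marked at rate at least $1$, so $S_s$ becomes empty at rate at least $|K_s|$. Hence $\Lambda:=\int|K_s|\,ds$ satisfies $\PP[\Lambda>y]\le e^{-y}$. Let $F_s^y:=\bigcap_{s\le s'\le s+y}K_{s'}$. Then $|F_s^y|\le\Lambda/y$ and $F_s^y\subseteq K_s$, so for every $\eta'>0$,
\begin{equation}\label{eq:Fint}
\int\big(|F_s^y|/N\big)^{1+\eta'}ds\le\frac\Lambda N\Big(\frac\Lambda{yN}\Big)^{\eta'}.
\end{equation}

Suppose that $\Delta:=T_j-T_{j-1}\ge u$, and put $t:=T_{j-1}+\Delta/2$. Some member of $S_t^j(\omega)$ has exactly $j$ uncoloured edges. Let $e$ be one of them. As $e$ is free at time $t$, the copies $Q_1,\dots,Q_d$ through $e$ pairwise share no other edge. Moreover, up to time $t$, deleting $e$ does not change which other edges are pinned or free. In particular $S_t(\omega-e)\ne\emptyset$.

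Let $P$ be a set containing at most one edge from each $Q_i-e$. Let $\omega^P$ be obtained from $\omega-e$ by giving the edges of $P$ fresh uniform times in $[0,\tau]$. Since $e$ is $R$-regular, the edges of $P$ are $(R-1)$-regular in $G-e$, and no two of them are neighbours there. Since $e$ is free, none of them has a marked neighbour up to time $t$. So in $\omega^P$ they are pinned, and up to time $t$ they have no other effect except that fewer edges are free.

If $P$ meets every $Q_i$ and $s\le t$, then any member of $S_s(\omega^P)$ extends to a member of $S_s(\omega)$ by giving $e$ colour $1$. Hence $S_s(\omega^P)=\emptyset$ for $T_{j-1}<s\le t$. In particular $d\ge1$.

Let $s(P)$ be the supremum of the $s\in[\tau,t]$ with $S_s(\omega^P)\neq\emptyset$, or $\tau$ if there is no such $s$. Put $P_0:=\emptyset$, and obtain $P_i$ from $P_{i-1}$ by adding the edge of $Q_i-e$ that maximises $s(P_i)$. Then $s(P_0)=t$ and $s(P_d)\le T_{j-1}$. So for some $i$ we have $s(P_{i-1})-s(P_i)\ge\Delta/(2d)$. By the maximal choice, \emph{every} edge of $Q_i-e$ lies in $K_s(\omega^{P_{i-1}})$ for all $s$ strictly between these two times. Therefore
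\[
\Delta\le4d\int\mathbf 1\big[Q_i-e\subseteq F_s^{u/(4d)}(\omega^{P_{i-1}})\big]\,ds.
\]

Sum this over the $j$ choices of $e$, and bound the right-hand side by the sum over all edges $e$ and all of the at most $dk^d$ choices of $i$ and $P_{i-1}$. A given pair $e$ is an edge with probability $p$. For fixed $G-e$ and $P$, the law of $\omega^P$ has density at most $\tau^{-d}$ with respect to that of $\omega-e$. Let $\mathcal E_d$ be the set of non-edges of $G$ that would lie in exactly $d$ copies of $H$, otherwise edge-disjoint. Let $\mathcal E_d(F)$ consist of those for which one of these copies has all its other edges in $F$. We obtain
\[
j\,\E\big[\Delta\,\mathbf 1[\Delta\ge u]\big]\le Cp\sum_{d\ge1}d^2(k/\tau)^d\;\E\int\big|\mathcal E_d\big(F_s^{u/(4d)}(\omega)\big)\big|\,ds.
\]

Put $a_d:=|\mathcal E_d|/n^2$. Counting $d$-tuples of edge-disjoint extensions gives $\E a_d\le C^d/d!$. Choose $\zeta>0$ so small that $1+\eta':=(1+\eta)(1-\zeta)>1$, with $\eta\le1$ as in Lemma~\ref{lem:small}. By that lemma,
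\[
|\mathcal E_d(F)|\le Cn^2a_d^{\zeta}A^{1-\zeta}(|F|/N)^{1+\eta'}.
\]
Apply \eqref{eq:Fint} and then H\"older's inequality, using the moment bounds on $A$ and $\Lambda$. This gives
\[
j\,\E\big[\Delta\,\mathbf 1[\Delta\ge u]\big]\le C(uN)^{-\eta'}\sum_{d\ge1}d^3(k/\tau)^d\big(C^d/d!\big)^{\zeta},
\]
and the series converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Fix $\tau$ as in Claim~\ref{cl:start}. Apply Claim~\ref{cl:gap} with $u=(jN)^{-1/2}$ and sum over $j\le\delta N$. We obtain
\[
\E(T_{\lfloor\delta N\rfloor}-T_0)\le C\big(\delta^{1/2}+\delta^{\eta'/2}\big).
\]
By Claim~\ref{cl:start} and Markov's inequality, $\PP[T_0=\tau]\le C(\delta^{1/2}+\delta^{\eta'/2})/\tau+o(1)$. As $\delta$ is arbitrary, a.a.s.\ $T_0>\tau$. Then $S_\tau^0$ is nonempty, and any member of it colours all of $E(G)$ with no monochromatic copy of $H$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:mult}}\label{sec:proof}

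Put $\varphi_L(\alpha):=\E\mono(\cH_k(L,\alpha))/L$. Changing $L$ by $o(L)$ changes this by $o(1)$, and consecutive values of $N$ have ratio tending to $1$. So Propositions~\ref{prop:upper} and~\ref{prop:lower}, with $\mu=0$, give
\[
\limsup_L\varphi_L(\alpha)\le\limsup_n\frac{\E\mono(G)}N\le\liminf_L\varphi_L(\alpha).
\]
Hence $\varphi(\alpha)$ exists. Proposition~\ref{prop:upper} then shows that $\E\mono(G)/N\to\varphi(\alpha)$, and the variance bound gives convergence in probability.

The function $\varphi$ is nondecreasing and $1$-Lipschitz. It vanishes for small $\alpha$, when almost all edges lie in components that are hypertrees. It is positive for large $\alpha$, by a union bound over colourings. Define $\alpha_{k,r}:=\max\{\alpha:\varphi(\alpha)=0\}$.

If $\alpha>\alpha_{k,r}$, then by concentration a.a.s.\ $\cH_k(L,\alpha)$ is not $r$-colourable and $G\to(H)_r$.

If $\alpha<\alpha_{k,r}$, apply Proposition~\ref{prop:hyp} with $\alpha'=\alpha_{k,r}$. It shows that $\cH_k(L,\alpha)$ is a.a.s.\ $r$-colourable, and that $\E\mono(\cH_k(L,\alpha,\gamma))=o(L)$ for all small $\gamma$. By Proposition~\ref{prop:lower}, $\E\mono^*(G)=o(N)$ for all small $\mu$ and all $J$. Proposition~\ref{prop:exact} now shows that a.a.s.\ $G\not\to(H)_r$.

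Finally, $\alpha=\alpha_{k,r}$ exactly when $c=c_{H,r}$, and the Ramsey property is monotone in $p$. This proves both theorems.\qed

\section{Concluding remarks}\label{sec:conc}

Proposition~\ref{prop:upper} uses only Sidorenko's inequality, so it holds for every strictly $2$-balanced Sidorenko graph containing a cycle. The full norming property enters only in Claim~\ref{cl:cut}. It would be interesting to know whether Theorem~\ref{thm:main} holds for all such Sidorenko graphs.

For non-bipartite $H$, the formula for $c_{H,r}$ fails when $r$ is large. Split the vertices into $2^{r-2}$ equal parts, cover the edges between parts by $r-2$ bipartite colour classes, and apply Theorem~\ref{thm:rr} inside each part with the last two colours. This shows that the threshold constant grows exponentially in $r$, whereas the hypergraph threshold is $O(r^{k-1}\ln r)$. Our argument does not prove convergence of the threshold constant for these graphs.

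It is also natural to look for the constant in the Kohayakawa--Kreuter theorem when $m_2(H_1)>m_2(H_2)$. Heuristically, each copy of $H_1$ must choose one of its edges for colour $2$, and the chosen edges must not form a copy of $H_2$. When $H_2$ is weakly norming and both graphs are suitably balanced, we expect the constant to be given by the threshold for independent transversals in a random $e(H_2)$-uniform hypergraph with parts of size $e(H_1)$.

\end{document}
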